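\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newtheorem{step}{Step}
\setlist[enumerate]{leftmargin=*,label=\rm(\alph*)}
\newcommand{\ku}{\Bbbk}
\newcommand{\CC}{\mathbb C}
\newcommand{\ot}{\otimes}
\newcommand{\uno}{\mathbf 1}
\newcommand{\toba}{\mathscr B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\oM}{\overline M}
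\newcommand{\yd}[1]{{}^{#1}_{#1}\mathcal{YD}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\co}{co}

\begin{document}
\title[Rigidity of Hopf algebras of Nichols type]
{On the rigidity of Hopf algebras of Nichols type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rigidity theorem for non-semisimple finite-dimensional Hopf algebras
in characteristic 0. It applies to every Hopf algebra $H$ whose Hopf coradical
is semisimple, is basic, or has the Chevalley property, and to the finite quantum
subgroups of simple quantum groups. For such $H$, the cohomology of the Drinfeld
double vanishes in all odd degrees, and the Morita class of $H$ is open in the
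variety of Hopf algebras. Thus Kaplansky's tenth conjecture holds for these Hopf
algebras up to Morita equivalence. We also solve the lifting problem over these
Hopf coradicals: every lifting is a cocycle deformation. The proofs use Hodge
theory on configuration spaces and no classification of Nichols algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The context}
Let $\ku$ be an algebraically closed field of characteristic 0. All Hopf algebras
over $\ku$ in this paper are finite-dimensional. Two of them are \emph{Morita
equivalent} if their braided categories of Yetter-Drinfeld modules are equivalent.

Semisimple Hopf algebras are rigid \cite{St}, and so are fusion categories, by
Ocneanu's theorem \cite{ENO}. Hence there are finitely many in each dimension.
Without semisimplicity there are continuous families, contrary to Kaplansky's
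tenth conjecture \cite{AS1}, and even infinitely many twist classes in a fixed
dimension \cite{EG}. However, the liftings of a Nichols algebra of diagonal type
are all Morita equivalent \cite{Ma,AnG}. The proof in \cite{AnG} depends on the
list of these Nichols algebras and on their defining relations. One would like to
know whether it reflects a general rigidity theorem.

The same issue arises in the classification method of \cite{AC}. Let $L=H_{[0]}$
be the Hopf coradical of $H$, that is, the subalgebra generated by the coradical.
The standard filtration gives $\gr H\simeq R\# L$, where the \emph{diagram} $R$ is
a connected graded Hopf algebra in $\yd L$. There are two tasks:
\begin{enumerate}
\item to describe the possible diagrams $R$;
\item to describe the liftings $H$ of $R\# L$.
\end{enumerate}
Andruskiewitsch and Angiono \cite{AA} solved the first when $L$ is basic with
abelian group of characters: $R$ is the Nichols algebra of a semisimple object.
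They asked for the liftings \cite[Question 3]{AA}, and whether semisimplicity
persists for other $L$ \cite[Question 5]{AA}. The liftings have been computed for
particular $L$, see e.g.\ \cite{GG,XH}.

\subsection{Hopf algebras of Nichols type}
If $B$ is a Hopf algebra in a braided tensor category $\Cc$, then $\Yc(B)$ denotes
the category of Yetter-Drinfeld modules over $B$ in $\Cc$. A Nichols algebra
$\toba(V)$ is \emph{finite} if it vanishes in large degrees.

\begin{definition}
A Hopf algebra $H$ is \emph{of Nichols type} if there is a braided equivalence
$\yd H\simeq\Yc(B)$, where $B$ is a finite Nichols algebra in a braided fusion
category. It is \emph{virtually of Nichols type} if $\yd H$ has a Tannakian
subcategory $\rep\Gamma$ such that the de-equivariantization of its centralizer
is of the form $\Yc(B)$, with $B$ as before.
\end{definition}

Both classes are stable under duals, twists and cocycle deformations. Semisimple
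Hopf algebras are of Nichols type, with $B=\uno$. By Theorem \ref{thm:liftings}
below, $H$ is of Nichols type as soon as $H_{[0]}$ is. So the first class contains,
successively:
\begin{itemize}[leftmargin=*,label=$\circ$]
\item the Hopf algebras whose coradical is a subalgebra, e.g.\ the pointed ones;
\item their duals, which have the Chevalley property, e.g.\ the basic ones;
\item those whose Hopf coradical is one of the latter, and so on.
\end{itemize}
If $\ku^\Gamma\hookrightarrow H\twoheadrightarrow K$ is a central extension with
$K$ of Nichols type, then $\rep H$ is a $\Gamma$-extension of $\rep K$. Thus $H$ is
virtually of Nichols type, by the description of the center in \cite{GNN}, whose
argument carries over to finite tensor categories. This covers the finite quantum
subgroups classified in \cite{AG}.

\subsection{The main result}
Let $D(H)$ be the Drinfeld double of $H$.

\begin{theorem}\label{thm:main}
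Let $H$ be virtually of Nichols type.
\begin{enumerate}
\item $\Ext^n_{D(H)}(\ku,\ku)=0$ for every odd $n$.
\item The Hopf algebras Morita equivalent to $H$ form a Zariski open subset of the
variety of Hopf algebra structures on the vector space $H$.
\item If $H$ is quasitriangular, then every quasi-bialgebra in a Zariski
neighborhood of $H$ is twist equivalent to $H$.
\end{enumerate}
\end{theorem}

The model for (a) is the computation of the cohomology of small quantum groups
\cite{GK,BNPP}. Parts (b) and (c) extend Ocneanu rigidity beyond the semisimple
case. A variety contains only finitely many pairwise disjoint non-empty open sets,
so (b) gives:

\begin{coro}
In each dimension, the Hopf algebras virtually of Nichols type form an open set,
which is a finite union of Morita classes. Every irreducible component that meets
this set contains a dense Morita class.
\end{coro}

\subsection{Liftings}
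Our second result answers \cite[Question 3]{AA} in the sense of \cite{AnG}, and
answers \cite[Question 5]{AA} for all Hopf algebras of Nichols type.

\begin{theorem}\label{thm:liftings}
Let $L$ be of Nichols type.
\begin{enumerate}
\item If $Z\in\yd L$ and $\dim\toba(Z)<\infty$, then $Z$ is semisimple.
\item If $H_{[0]}\simeq L$, then the diagram of $H$ is a Nichols algebra
$\toba(Z)$, and $H$ is a cocycle deformation of $\toba(Z)\# L$. Moreover, $H$ is
of Nichols type.
\end{enumerate}
\end{theorem}

We are mainly interested in non-semisimple $L$. The semisimple case starts the list
of examples above. For group algebras it contains the generation conjecture of
\cite{AS2}, see \cite{An,AHV} for abelian groups and for odd dimension.

We do not know how to treat an arbitrary Hopf algebra generated by its coradical.
In particular the following remains open. By \S\ref{subsec:def}, a positive answer
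would give finitely many Morita classes in every dimension.

\begin{question}
Does $\Ext^3_{D(H)}(\ku,\ku)$ vanish for every $H$?
\end{question}

\subsection{Parity}
Let $\Tor_i=\Tor_i^B(\uno,\uno)$ and $\Cotor^i=\Cotor^i_B(\uno,\uno)$ be the
homology of the bar complex and the cohomology of the cobar complex of $B$.
Everything follows from the next statement, in which gradings are forgotten.

\begin{theorem}\label{thm:parity}
Let $B$ be a finite Nichols algebra in a braided fusion category $\Cc$. If $i+j$ is
odd, then $\Hom_{\Cc}(\Tor_i,\Tor_j\oplus\Cotor^j)=0$.
\end{theorem}

The cases $(i,j)=(2,1)$ and $(3,0)$ are the rigidity conditions studied in
\cite{AKM} and \cite{AAM}, where they were checked for braidings of diagonal type
and for other families of examples. See also \cite{Me}.

Here is the idea of the proof. We deform the Verma modules $M(\lambda)$ over
$\CC[[\hbar]]$ and attach to each a Laurent series $w_\lambda$, a modified dimension
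in the spirit of \cite{GKP}. Suppose that $\lambda$ occurs in the first Jantzen
layer of $M(\mu)$. Finiteness of $B$ gives a linear relation between the leading
coefficients of $w_\lambda$ and $w_\mu$. The Hodge-Riemann relations show that the
coefficients of this relation are positive. So $w_\lambda$ and $w_\mu$ have opposite
signs, and this sign detects the parity of the homological degree.

We use three external results: the localization theorem of Kapranov and Schechtman
\cite{KS}, which goes back to \cite{BFS}; the polarized form, due to Davis and
Vilonen \cite{DV}, of the theorem of Beilinson and Bernstein on Jantzen filtrations
\cite{BB}; and Godfard's Hodge structures on braid group representations
\cite{G1,G2}. The last is immediate when $\Cc$ is unitary, as it is for pointed and
basic Hopf algebras. Our use of pointwise purity is modeled on \cite{BGS}.

\medbreak
In Section \ref{sec:braids} we replace $\Cc$ by a category generated by braids.
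Section \ref{sec:verma} contains the linear relation and Section \ref{sec:signs}
the proof of Theorem \ref{thm:parity}. Theorems \ref{thm:main} and
\ref{thm:liftings} are proved in Section \ref{sec:hopf}.

\subsubsection*{Notations}
The letters $\lambda,\mu,\nu,\tau$ denote simple objects. If $X$ is an object or a
sheaf with values in a semisimple category, then $X_\lambda=\Hom(\lambda,X)$. We
write $\Pc(R)$ for the primitive part of $R$ and $B^+$ for the augmentation ideal of
$B$. A \emph{variation} is a polarized complex variation of Hodge structure. Mixed
Hodge modules \cite{Sa} have complex coefficients, as in \cite{DV}.

The data in Theorem \ref{thm:parity} are defined over a countable algebraically
closed field. So we may and do assume that $\ku=\CC$ in Sections
\ref{sec:braids}--\ref{sec:signs}.

\section{Nichols algebras and braids}\label{sec:braids}

\subsection{Preliminaries}
We fix a braided fusion category $\Cc$ and $0\ne V\in\Cc$ such that
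$B=\toba(V)=\oplus_{i=0}^dB^i$, with $\omega:=B^d\neq0$. By the theory of integrals
\cite{BKLT}, $\omega$ is invertible, and the components
\begin{equation}\label{eq:frob}
B^i\ot B^{d-i}\to\omega,\qquad \omega\to B^i\ot B^{d-i}
\end{equation}
of the multiplication and of the comultiplication are non-degenerate.

\begin{theorem}[\cite{G1,G2}]\label{thm:godfard}
For simple $\lambda_1,\dots,\lambda_n,\nu\in\Cc$, the local system with fiber
$\Hom(\nu,\lambda_1\ot\dots\ot\lambda_n)$ on the space of $n$ distinct ordered
points of $\CC$ underlies a variation. In particular it is semisimple.
\end{theorem}

This property passes to direct images under finite coverings, and to direct summands
\cite{De}. Hence the image $\Ac_n$ of the group algebra of the braid group in
$\End(V^{\ot n})$ is semisimple, and each simple $\Ac_n$-module underlies a
variation, which we take of weight 0. The full twist is central in $\Ac_n$ and
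quasi-unipotent \cite{E}, so it has finite order.

Let a group of points collide, by scaling it with a parameter $u\to0$. The monodromy
around $u=0$ is a full twist. So, after extracting a root of $u$, these variations
extend to $u=0$. We call the restriction to $u=0$ the \emph{limit}. It is a
variation of weight 0 on a product of two configuration spaces. Limits along
disjoint or nested groups commute with each other.

\subsection{The category generated by the braids}
We need projectors that are self-adjoint for the polarizations. To obtain them we
discard some morphisms of $\Cc$.

Consider $\mathbb Z$-graded objects of $\Cc$, with $V$ in degree 1. Let $\Sc^+$ be
the subcategory whose objects are the direct sums of images of idempotents of the
$\Ac_n$, and whose morphisms are induced by elements of the $\Ac_n$. It is
semisimple and braided. It contains $B^i$, the image of the quantum symmetrizer,
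and all the structure maps of $B$. Its simple objects $\lambda$ of degree $n$
correspond bijectively to the simple $\Ac_n$-modules
$\Kc_\lambda=\Hom_{\Sc^+}(\lambda,V^{\ot n})$.

Some positive power $\varpi$ of $\omega$ is a degree shift of $\uno$. Let $\Sc$ be
the category whose objects are the direct sums of objects $X\ot\varpi^j$, with
$X\in\Sc^+$ and $j\in\mathbb Z$. Its morphisms are those $f$ such that
$f\ot\id_{\varpi^j}$ belongs to $\Sc^+$ for $j\gg0$.

\begin{lemma}
$\Sc$ is a rigid semisimple braided tensor category.
\end{lemma}
\begin{proof}
The spaces $\Hom_{\Sc^+}(X\ot\varpi^j,X'\ot\varpi^j)$ increase with $j$ inside
$\Hom_{\Cc}(X,X')$, so they stabilize. Thus $\Sc$ is semisimple. The object $\omega$
is invertible in $\Sc$. The zigzag composites of the maps \eqref{eq:frob} lie in
$\Sc$. They are invertible in $\Cc$, hence in $\Sc$. So $V$ has a dual, and then
every object has one.
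\end{proof}

\begin{lemma}\label{lem:variation}
Let $\lambda_1,\dots,\lambda_k,\nu\in\Sc$. Consider the local system with fiber
\[\Hom_{\Sc}(\nu,V^{\ot N}\ot\lambda_1\ot\dots\ot\lambda_k)\]
on the configurations of $N$ unordered points and $k$ marked points. It underlies a
variation of weight 0 with the following property. For any group of points
containing a marked one, the isotypic projectors of the tensor product of the
objects in the group are self-adjoint endomorphisms of the limit variation.
\end{lemma}
\begin{proof}
Tensoring the $\lambda_i$ and $\nu$ with matching powers of $\varpi$ does not change
the local system. So we may assume that all objects and morphisms involved lie in
$\Sc^+$.

Start from the variation $\Kc_\nu$ and let $k$ groups, of $\deg\lambda_1,\dots,
\deg\lambda_k$ points, collide. Our local system is the multiplicity space of
$\Kc_{\lambda_1}\boxtimes\dots\boxtimes\Kc_{\lambda_k}$ in the limit. It is a
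variation by the theorem of the fixed part.

Each projector in the statement is induced by an isotypic projector of $\Kc_\nu$
for the braid group of a larger group of points. This is self-adjoint, because every
simple module $\Kc_\lambda$ is isomorphic to its Hermitian dual. By the theorem of
the fixed part, it is an endomorphism of the limit along the larger group. It
remains so in further limits, and limits commute.
\end{proof}

\subsection{Transparent objects}
An object $\tau\in\Sc$ is \emph{transparent} if $c_{X,\tau}c_{\tau,X}=\id$ for all
$X\in\Sc$. Set $\delta_X=\operatorname{ev}\circ c_{X,X^*}\circ\operatorname{coev}$.
By semisimplicity, $\delta_\lambda\neq0$ for simple $\lambda$. The next lemma will
let us return from $\Sc$ to $\Cc$.

\begin{lemma}\label{lem:transparent}
Suppose that $\lambda,\mu\in\Sc$ have a common simple summand in $\Cc$. Then
$\lambda\subset\tau\ot\mu$ for some simple transparent $\tau$. The partial trace
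over $\tau$ of the $\lambda$-isotypic projector $\pi$ of $\tau\ot\mu$ is
$a\id_\mu$, with $a>0$.
\end{lemma}
\begin{proof}
Some simple summand $\tau$ of $\lambda\ot\mu^*$ in $\Sc$ contains $\uno$ in $\Cc$,
and then $\lambda\subset\tau\ot\mu$. For $X\in\Sc$, the morphism
$\tau\to\tau\ot X\ot X^*$ corresponding to $c_{X,\tau}c_{\tau,X}-\id$ kills this
copy of $\uno$. A non-zero morphism of $\Sc$ with simple source is split injective.
So this morphism is 0, and $\tau$ is transparent.

The local system with fiber $\Hom(\mu,\tau^*\ot\tau\ot\mu)$ is trivial, so its
variation is constant. Let $p$ be the projector onto $\uno\subset\tau^*\ot\tau$. By
Lemma \ref{lem:variation}, $p$ and $\pi$ act on the fiber as orthogonal projectors
for the Hodge metric. Hence $a/\delta_\tau=\operatorname{tr}(p\pi)\ge0$. Also
$a\delta_\mu=[\tau\ot\mu:\lambda]\,\delta_\lambda\ne0$. Therefore
$a/\delta_\tau>0$ and $\delta_\lambda/(\delta_\tau\delta_\mu)>0$.

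The last inequality holds for any simple $\mu$ and any simple
$\lambda\subset\tau\ot\mu$. By induction, $\delta_X/\delta_\tau^k>0$ for
$0\ne X\subset\tau^{\ot k}$. Now $\Sym^k\tau\neq0$, as it contains $\uno$ in $\Cc$,
and its dimension is $\binom{\delta_\tau+k-1}{k}$. Thus $1+j/\delta_\tau>0$ for all
$j\ge0$. This gives $\delta_\tau>0$, and so $a>0$.
\end{proof}

\section{Verma modules}\label{sec:verma}

In this Section and the next, $\Yc$ is the category of Yetter-Drinfeld modules over
$B$ in $\Sc$. It is abelian, rigid and braided. See \cite{Be} for the general theory.

\subsection{Deformed Verma modules}
Let $\Oc=\CC[[\hbar]]$. We extend scalars in $\Sc$ to $\Oc$ and add a second grading,
the \emph{charge}. We multiply $c_{X,X'}$ by $e^{\hbar ab}$ when $X$ has degree $a$
and $X'$ has charge $b$. We give $B$ charge 0. A Yetter-Drinfeld module over $B$ in
this category, free over $\Oc$, is called a \emph{lattice}. A bar denotes reduction
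modulo $\hbar$, with values in $\Yc$.

For $X\in\Sc$, the \emph{Verma module} $M(X)$ and the \emph{dual Verma module}
$M^\vee(X)$ are lattices of charge 1 with underlying object $B\ot X$. The first has
the regular action and the coadjoint coaction. The second has the adjoint action
and the regular coaction. We use the following standard facts.
\begin{enumerate}[label=\rm(V\arabic*)]
\item\label{v1} $\Hom(\oM(X),Y)=\Hom(X,Y^{\co B})$ and
$\Hom(Y,\oM{}^\vee(X))=\Hom(Y/B^+Y,X)$. The same holds for lattices of charge 1.
\item\label{v2} $Y\ot\oM(X)$ is a free $B$-module on $Y\ot X$, and
$Y\ot\oM{}^\vee(X)$ is a cofree comodule.
\item\label{v3} The $B$-invariants of a free module $B\ot X$ are $\omega\ot X$. The
cofree comodule $B\ot X$ is free over $B^*$ on $\omega\ot X$. Consequently
$\Hom(\oM{}^\vee(X),Y)=\Hom(\omega\ot X,Y^B)$.
\end{enumerate}
Here \ref{v3} comes from \eqref{eq:frob}.

Let $s=s_X\colon M(X)\to M^\vee(X)$ be the morphism that is the identity on $X$, and
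let $L(X)$ be the image of $\overline s_X$. Then $L(\lambda)$ is simple, since a
non-zero subobject contains the coinvariants $\lambda$, which generate it. By the
formula for the adjoint action, $s$ is a polynomial in $e^{\hbar}$ (or in
$e^{-\hbar}$, according to conventions) with constant term the identity. So $s$ is
invertible over $\CC((\hbar))$.

The \emph{Jantzen filtrations} $J^i$ of $\oM$ and $J_i$ of $\oM{}^\vee$ are the
images of $M\cap\hbar^is^{-1}M^\vee$ and of $M^\vee\cap\hbar^{-i}sM$. The map
$\hbar^{-i}s$ induces an isomorphism
\[\sigma_i\colon\ \gr^i\oM=J^i/J^{i+1}\longrightarrow\gr_i\oM{}^\vee=J_i/J_{i-1}.\]

Let $r(\lambda)$ be the valuation of the scalar by which $s_\lambda$ acts on
$\omega\ot\lambda$. By \ref{v3}, $\hbar^{r(\lambda)}s_\lambda^{-1}$ is a morphism of
lattices, and it is not divisible by $\hbar$. The image of its reduction is
$J^{r(\lambda)}$, which is therefore generated by $\omega\ot\lambda$. Hence
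\begin{equation}\label{eq:socle}
J^{r(\lambda)+1}=0,\qquad J^{r(\lambda)}\text{ is simple and is the socle of }\oM(\lambda).
\end{equation}

\subsection{Modified dimensions}

\begin{lemma}\label{lem:proj}
The objects $\oM{}^\vee(\lambda)\ot\oM(\mu)^*$ are injective and projective in $\Yc$.
The injective hull $Q$ of $\uno$ is also its projective cover.
\end{lemma}
\begin{proof}
By \ref{v1} and \ref{v2},
$\Hom(Y,\oM{}^\vee(\lambda)\ot\oM(\mu)^*)=\Hom_{\Sc}(Y\ot\mu,\lambda)$, which is
exact in $Y$. In a rigid abelian tensor category, injective objects are projective.
Taking $\lambda=\mu$ shows that $Q$ exists. Let $T$ be its simple top. If $P$ is
projective, both $\dim\Hom(\uno,P)$ and $\dim\Hom(P,T)$ equal the multiplicity of
$Q$ in $P$. For $P=\oM{}^\vee(\lambda)\ot\oM(\uno)^*$, \ref{v1}--\ref{v3} turn this
into $\dim\Hom_{\Sc}(\uno,\lambda)=\dim\Hom_{\Sc}(\lambda,T)$. So $T\simeq\uno$.
\end{proof}

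Let $P$ be a lattice of charge 0 with $\overline P$ projective. The change of the
braiding does not affect such lattices, so $P\simeq\overline P\ot\Oc$ by
projectivity. Write $P=(Q\ot F)\oplus P'$, where $F$ is a free $\Oc$-module and $Q$
is not a summand of $\overline{P'}$. Fixing non-zero maps $\uno\to Q\to\uno$, we get
$\Hom(\uno,P)=F$ and $\Hom(P,\uno)=F^*$. This defines a perfect pairing
\[\Hom(\uno,P)\times\Hom(P,\uno)\to\Oc.\]
It is natural in $P$, because an endomorphism of $Q$ acts by the same scalar on the
top and on the socle.

Let $E$ be an iterated extension of Verma modules and $E'$ one of dual Verma modules.
Morphisms $h\colon E\to E'$ and $k\colon E'\to E$ yield morphisms
$(h\ot\id)\operatorname{coev}$ and $\operatorname{ev}c_{E,E^*}(k\ot\id)$, into and
out of $P=E'\ot E^*$. We denote their pairing by $\langle h,k\rangle\in\Oc$, and
extend it bilinearly to $\CC((\hbar))$. Set
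\[w_\lambda=\langle s_\lambda,s_\lambda^{-1}\rangle.\]
The module $\Hom(M(\lambda),M^\vee(\lambda))$ is generated by $s_\lambda$. Its dual
$\Hom(M^\vee(\lambda),M(\lambda))$ has rank one, so it is generated by
$\hbar^{r(\lambda)}s_\lambda^{-1}$. As the pairing is perfect,
\begin{equation}\label{eq:val}
w_\lambda\text{ has valuation }-r(\lambda).
\end{equation}
Let $\ell_\lambda\in\CC^\times$ be the leading coefficient of $w_\lambda$.

\begin{lemma}\label{lem:descent}
If $\lambda,\mu\in\Sc$ have a common simple summand in $\Cc$, then
$\ell_\lambda/\ell_\mu>0$.
\end{lemma}
\begin{proof}
Take $\tau,\pi,a$ as in Lemma \ref{lem:transparent}. As $\tau$ is transparent, it is
a lattice of charge 0 with trivial action and coaction, and
$M(\tau\ot\mu)\simeq\tau\ot M(\mu)$. For $s=s_{\tau\ot\mu}$, additivity gives
$\langle s\,M(\pi),s^{-1}\rangle=[\tau\ot\mu:\lambda]\,w_\lambda$. Now apply
naturality to the morphism that contracts $\tau$ with $\tau^*$. It shows that the
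same pairing equals $a\,w_\mu$, up to a power of $e^\hbar$.
\end{proof}

\subsection{A linear relation}
Let $\Sigma\neq0$ be a finite-dimensional vector space. Suppose that we have morphisms
\[\varphi\colon\Sigma\ot\oM(\lambda)\to\oM(\mu),\qquad
\psi\colon\oM{}^\vee(\mu)\to\Sigma\ot\oM{}^\vee(\lambda)\]
such that, for all $i\ge0$ and with $J_{-1}=0$,
\begin{equation}\label{eq:hyp}
\varphi(J^i)\subset J^{i+1},\qquad\psi(J_i)\subset J_{i-1},\qquad
\psi\sigma_1\varphi=\sigma_0.
\end{equation}
Let $r=\max(r(\lambda),r(\mu))\ge1$. By \eqref{eq:socle}, $\gr^r\oM(\mu)$ is simple or
zero. So its endomorphism
\begin{equation}\label{eq:kappa}
\varphi\,\sigma_{r-1}^{-1}\,\psi\,\sigma_r
\end{equation}
is a scalar $\kappa$. We put $\kappa=0$ if $r>r(\mu)$.

\begin{prop}\label{prop:relation}
$\hbar^r\big((\dim\Sigma)\,w_\lambda+\kappa\,w_\mu\big)\in\hbar\Oc$.
\end{prop}
\begin{proof}
Consider the fiber products
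\begin{align*}
E&=\{(x,y)\in(\Sigma\ot M(\lambda))\oplus M(\mu):\ \overline y=\varphi(\overline x)\},\\
E'&=\{(x,y)\in(\Sigma\ot M^\vee(\lambda))\oplus M^\vee(\mu):\ \overline x=\psi(\overline y)\}.
\end{align*}
They are extensions of Verma modules and of dual Verma modules, respectively. Set
\[h=(s_\lambda,\ \hbar^{-1}s_\mu),\qquad
k=(\hbar^{r-1}s_\lambda^{-1},\ \kappa\hbar^rs_\mu^{-1}).\]

Let $(x,y)\in E$. Since $\overline y\in J^1$, the element $\hbar^{-1}s_\mu y$ is
integral. Its reduction represents $\sigma_1\varphi(\overline x)$, so $\psi$ sends
it to $\sigma_0(\overline x)=\overline{s_\lambda x}$. Thus $h(E)\subset E'$.

Let $(x,y)\in E'$. Then $\overline y\in J_r$, hence $\overline x\in J_{r-1}$. Since
$r\ge r(\lambda)$, the element $\hbar^{r-1}s_\lambda^{-1}x$ is integral. Its reduction
represents $\sigma_{r-1}^{-1}\psi(\overline y)$. So $\varphi$ sends it to
$\kappa\sigma_r^{-1}(\overline y)\in\gr^r=J^r$, which is the reduction of
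$\kappa\hbar^rs_\mu^{-1}y$. Thus $k(E')\subset E$.

Therefore $\langle h,k\rangle\in\Oc$. Over $\CC((\hbar))$ both $E$ and $E'$ are direct
sums, and $\langle h,k\rangle=\hbar^{r-1}\big((\dim\Sigma)w_\lambda+\kappa w_\mu\big)$.
\end{proof}

\section{Perverse sheaves and signs}\label{sec:signs}

\subsection{Localization}
Let $X_N=\Sym^N\CC$, with origin $o=N\cdot0$. Let $f$ be the product of the $N$
points, and let $j\colon U_N\to X_N$ be the inclusion of $\{f\ne0\}$. For $m\le N$ we
regard $X_m$ as a closed subset of $X_N$, by adding $N-m$ points at $0$. Then $X_N$ is
the disjoint union of the $U_m$.

On the configurations of distinct non-zero points we have the local system
$V^{\ot N}\ot\mu$ with values in $\Sc$, where $\mu$ sits at $0$. We twist it by the
sign character, as in \cite{KS}. Let $\Ic_N(\mu)$ be its intermediate extension to
$U_N$, and set
\[\Mc_N(\mu)=j_!\Ic_N(\mu),\qquad\Mc^\vee_N(\mu)=j_*\Ic_N(\mu),\qquad
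\Lc_N(\mu)=j_{!*}\Ic_N(\mu).\]
Deform $\Ic_N(\mu)$ over $\Oc/\hbar^p$, by tensoring with the pull-back under $f$ of
the rank one local system with monodromy $e^\hbar$. For $p\gg0$, the map $j_!\to j_*$
defines Jantzen filtrations and isomorphisms $\sigma_i$, as before.

\begin{theorem}[{\cite[Theorems 3.3.1 and 3.3.3]{KS}}]\label{thm:KS}
Let $\mathcal V$ be an abelian braided category with biexact tensor product. The
connected graded bialgebras $A$ in $\mathcal V$ form a category equivalent to that of
factorizable $\mathcal V$-valued perverse sheaves $(\mathcal F_N)$ on the $X_N$. The
component $A^N$ is obtained from $\mathcal F_N$ by an exact functor of vanishing
cycles. The objects $H^{-i}(o^*\mathcal F_N)$ and $H^i(o^!\mathcal F_N)$ are the parts
of degree $N$ of $\Tor^A_i(\uno,\uno)$ and $\Cotor_A^i(\uno,\uno)$. The Nichols algebra
of $V$ corresponds to the intermediate extensions $\Omega_N$ of the local systems
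$V^{\ot N}$.
\end{theorem}

We need a version for modules, which is suggested in the introduction of \cite{KS}.
Let $F=(F_N)$ be a sequence of perverse sheaves on the $X_N$, constructible for the
stratification by multiplicities in which $0$ is distinguished. Spread $F_N$ by
translations to a perverse sheaf $\widetilde F_N$ on $\CC\times X_N$, the first
coordinate being the distinguished point. We call $F$ a \emph{factorizable module} if
it is provided with isomorphisms
\[\widetilde F_N\simeq\widetilde F_{N_0}\boxtimes\Omega_{N_1}\boxtimes\dots\boxtimes\Omega_{N_k}\]
over the configurations lying in disjoint discs, the first of which contains the
distinguished point, and these satisfy the axioms of \cite{KS}.

The sequences $\Mc(\mu)$, $\Mc^\vee(\mu)$, $\Lc(\mu)$ are factorizable modules. So are
their shifts, such as $(\Mc_{N-n}(\lambda))_{N\ge n}$. So are the deformations of
$\Mc$ and $\Mc^\vee$, for the braiding of Section \ref{sec:verma}. Indeed, the local
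systems factorize, and $j_!$, $j_*$ and intermediate extension are local and commute
with external products.

\begin{lemma}\label{lem:dictionary}
There is an exact faithful functor $\Theta$ from factorizable modules to
Yetter-Drinfeld modules. It sends $\Mc(\lambda)$, $\Mc^\vee(\lambda)$ and their shifts
to $\oM(\lambda)$, $\oM{}^\vee(\lambda)$, and it respects the Jantzen filtrations and
the $\sigma_i$.
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the direct sum of $\Sc$, in charge 0, and of the category of
$\Oc/\hbar^p$-modules in $\Sc$, in charge 1. The product of two objects of charge 1 is
declared to be 0. Push $\widetilde F_N$ forward along the finite map
$\CC\times X_N\to X_{N+1}$, and add $\Omega_{N+1}$ in charge 0. We get a factorizable
sheaf with values in $\mathcal V$.

By Theorem \ref{thm:KS}, it corresponds to a bialgebra $B\oplus Y$, where $Y$ has
charge 1. This means that $Y$ is a Hopf bimodule over $B$. So
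$Y\simeq\Theta(F)\ot B$ for a Yetter-Drinfeld module $\Theta(F)$, see \cite{BD}. The
functor $\Theta$ is exact and faithful.

The part of charge 1 of the bar complex of $B\oplus Y$ is the two-sided bar complex of
$Y$, shifted by 1. Hence $H^{-i}(o^*F)=\Tor_i^B(\uno,\Theta F)$. Dually,
$H^i(o^!F)=\Cotor^i_B(\uno,\Theta F)$. For the deformation of $\Mc(\lambda)$, or of a
shift, all stalks at $o$ vanish except the lowest one. So its image is free over $B$ on
its lowest component, and it is $M(\lambda)/\hbar^p$ by \ref{v1}. Dually, the
deformation of $\Mc^\vee(\lambda)$ gives $M^\vee(\lambda)/\hbar^p$. The map $j_!\to j_*$
is the identity on the lowest component, so it gives $s_\lambda$. The last claim
follows by exactness.
\end{proof}

\subsection{Weights}
Let $W$ denote the weight filtration and $(-)^h$ the Hermitian dual. The latter is a
local operation and it exchanges $j_!$ with $j_*$. We omit Tate twists, so that a
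polarization of $\mathcal G$ is an isomorphism $\mathcal G\to\mathcal G^h$.

\begin{theorem}[{\cite{BB}, \cite[\S3]{DV}}]\label{thm:DV}
Let $j\colon U\to X$ be a locally closed embedding of smooth varieties, where $U$ is
the complement of $\{f=0\}$ in its closure. Let $\mathcal G$ be a pure Hodge module of
weight $w$ on $U$, with polarization $q$. Then $J^ij_!\mathcal G=W_{w-i}$ and
$J_ij_*\mathcal G=W_{w+i}$. Moreover, $\gr_i(j_*q)\circ\sigma_i$ is a polarization of
$\gr^ij_!\mathcal G$.
\end{theorem}

The deformation parameter in \cite{DV} is a constant multiple of $\hbar$. We use it
whenever we speak of polarizations. Such a rescaling does not change
$\sigma_{r-1}^{-1}\sigma_1^{-1}\sigma_r$, the only combination that will matter.

By Lemma \ref{lem:variation}, $\Ic_N(\mu)$ is a polarized Hodge module of weight 0.
Thus $\gr^i\Mc_N(\mu)$ is pure of weight $-i$, and it is semisimple.

Let $N=n+m$. The set of pairs $(D,D')\in X_n\times U_m$ with $\max|D|<\min|D'|$ is an
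open neighborhood of $U_m$ in $X_N$. On this neighborhood,
\begin{equation}\label{eq:fact}
\Mc_N(\mu)\simeq\bigoplus_{\deg\lambda=\deg\mu+n}\Mc_n(\mu)_\lambda\boxtimes\Ic_m(\lambda),
\end{equation}
and similarly for $\Mc^\vee$. These isomorphisms come from the decomposition of
$V^{\ot n}\ot\mu$, and they respect the Jantzen filtrations and the $\sigma_i$.

For $n=\deg\lambda-\deg\mu$, let $A^i(\mu,\lambda)$ be the fiber of the summand of
$\gr^i\Mc_n(\mu)_\lambda$ supported at $o$. By semisimplicity and \eqref{eq:fact},
\begin{equation}\label{eq:layers}
\gr^i\Mc_N(\mu)\simeq\bigoplus_\lambda A^i(\mu,\lambda)\ot\Lc_{N+\deg\mu-\deg\lambda}(\lambda).
\end{equation}
We draw an \emph{arrow} $\mu\to\lambda$ if $A^1(\mu,\lambda)\ne0$. Arrows strictly
increase the degree. We also set
\[S=H^0(o^!\Mc_n(\mu))_\lambda,\qquad S'=H^0(o^*\Mc_n^\vee(\mu))_\lambda.\]
These are the fibers of the largest subobject, respectively quotient, supported at $o$.
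For $n>0$ they inherit Jantzen filtrations $S=S^1\supset S^2\supset\cdots$ and
$0=S'_0\subset S'_1\subset\cdots$.

\begin{lemma}\label{lem:paths}
Let $n=\deg\lambda-\deg\mu$.
\begin{enumerate}
\item If one of $A^i(\mu,\lambda)$, $H^{-i}(o^*\Lc_n(\mu))_\lambda$,
$H^i(o^!\Lc_n(\mu))_\lambda$ is non-zero, then there is a path of length $i$ from $\mu$
to $\lambda$.
\item If $n>0$ and there is no path of length 3 from $\mu$ to $\lambda$, then
$S/S^2=A^1(\mu,\lambda)$, and $\sigma_1$ induces an isomorphism $S/S^2\to S'_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be pure of weight $w$ and constructible for our stratification. Dilations
preserve the strata and contract $X_n$ to $o$. So $H^b(o^*F)=H^b(X_n,F)$ and
$H^b(o^!F)=H^b_c(X_n,F)$. In each equality one side has weights $\le w+b$ and the other
has weights $\ge w+b$. Thus both spaces are pure of weight $w+b$.

(a) We may assume that $n>0$. Then $o^*\Mc_n(\mu)=0$. Write $\gr^a=\gr^a\Mc_n(\mu)$. By
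purity, the spectral sequence of the weight filtration degenerates at $E_2$. Its part
of weight $-i$ is therefore an exact sequence
\[0\to H^{-i}(o^*\gr^0)\to H^{1-i}(o^*\gr^1)\to\dots\to H^{-1}(o^*\gr^{i-1})\to H^0(o^*\gr^i)\to0.\]
Here $\gr^0=\Lc_n(\mu)$. The first map is injective. With \eqref{eq:layers}, this proves
the claim for $H^{-i}(o^*\Lc_n(\mu))$ by induction on $i$. The last map is surjective,
and $H^0(o^*\gr^i)_\lambda=A^i(\mu,\lambda)$. This proves the claim for $A^i$, again by
induction. For the costalks we argue dually, using $o^!\Mc_n^\vee(\mu)=0$ and the
$\sigma_a$.

(b) The weight spectral sequence for $o^!\Mc_n(\mu)$ identifies $S/S^2$ with the kernel
of a map $A^1(\mu,\lambda)\to H^1(o^!\gr^2)_\lambda$. The one for $o^*\Mc_n^\vee(\mu)$
identifies $S_1'$, via the $\sigma_a$, with the cokernel of a map
$H^{-1}(o^*\gr^2)_\lambda\to A^1(\mu,\lambda)$. Both spaces involving $\gr^2$ vanish, by
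\eqref{eq:layers} and (a).
\end{proof}

\subsection{The sign of an arrow}

\begin{prop}\label{prop:sign}
If $\mu\to\lambda$ is an arrow, then $r(\lambda)=r(\mu)$ and $\ell_\lambda/\ell_\mu<0$.
\end{prop}
\begin{proof}
We argue by induction on $n=\deg\lambda-\deg\mu$. If there is a path of length 3 from
$\mu$ to $\lambda$, we apply the inductive hypothesis to its arrows. So assume that
there is none. Note that $n\le d$, as $\lambda$ occurs in $\oM(\mu)$.

Let $N=n+m$, and consider the sheaves $G=S\ot\Ic_m(\lambda)$ and $G'=S'\ot\Ic_m(\lambda)$
on $U_m$. By \eqref{eq:fact}, away from $X_{m-1}$ they are a subobject of $\Mc_N(\mu)$ and
a quotient of $\Mc_N^\vee(\mu)$, respectively. Adjunction gives morphisms
\[\varphi_N\colon j_!G=S\ot\Mc_m(\lambda)\to\Mc_N(\mu),\qquad
\psi_N\colon\Mc_N^\vee(\mu)\to j_*G'=S'\ot\Mc^\vee_m(\lambda).\]
They are determined by their restrictions to $U_m$, where they commute with
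factorization by the naturality of the braiding. So they are morphisms of factorizable
modules.

\begin{step}
\emph{The maps $\varphi_N$ and $\psi_N$ are morphisms of mixed Hodge modules. The
polarization $q$ of $\Ic_N(\mu)$ induces an isomorphism $q'\colon G'\to G^h$, and
$\varphi_N^h\circ j_*q=j_*q'\circ\psi_N$.}
\end{step}
Let $p_\lambda$ be the projector in \eqref{eq:fact}. Then $G$ is the image of
$p_\lambda$ on the largest subobject supported on $U_m$, and that subobject is a mixed
Hodge module. We must see that $p_\lambda$ acts on it by a Hodge morphism.

Consider $(u,D,D')\mapsto uD+D'$, defined on the open subset of $\CC\times X_n\times U_m$
where $uD$ and $D'$ are disjoint. It is smooth for $u\ne0$. Pulling back and taking
nearby cycles at $u=0$ gives an exact functor $\operatorname{Sp}$ on mixed Hodge
modules, which is the identity on those supported on $U_m$. The perverse sheaf
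underlying $\operatorname{Sp}\Mc_N(\mu)$ is the right side of \eqref{eq:fact}, on the
whole of $X_n\times U_m$. Therefore $\operatorname{Sp}\Mc_N(\mu)$ is obtained from the
limit variation by intermediate extension followed by $j_!$. By Lemma
\ref{lem:variation}, $p_\lambda$ is a Hodge endomorphism of it, and so of its largest
subobject supported on $U_m$. The same argument applies to $G'$.

The isomorphism $j_*q\colon\Mc_N^\vee(\mu)\to\Mc_N(\mu)^h$ identifies the largest
quotient supported on $U_m$ with the dual of the largest such subobject. It respects the
$\lambda$-components, since $p_\lambda$ is self-adjoint. This gives $q'$. The formula
holds because duality exchanges the two adjunction maps.

\begin{step}
\emph{Construction of $\varphi$ and $\psi$ satisfying \eqref{eq:hyp}.}
\end{step}
By \eqref{eq:fact}, $W_{-a}G=S^a\ot\Ic_m(\lambda)$. The perverse sheaf $G$ is semisimple.
So, as a mixed Hodge module, $G$ is a direct sum of terms $\Hom(I,G)\ot I$, where $I$ is
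simple of weight 0 and $\Hom(I,G)$ is a mixed Hodge structure. It follows that
\[W_{-k}\,j_!G=\sum_{a+b=k}S^a\ot J^b\Mc_m(\lambda).\]
It also follows that $\gr^{k-1}j_!\mathcal G$ is a direct summand of the Hodge module
$\gr^W_{-k}j_!G$, where $\mathcal G=\gr^W_{-1}G$. The dual statements hold for $j_*G'$.

Choose a complement $\Sigma$ of $S^2$ in $S$. By Lemma \ref{lem:paths}\,(b),
$\Sigma\neq0$ and $\sigma_1\colon\Sigma\to S_1'$ is bijective. Choose a map
$\rho\colon S'\to\Sigma$ extending $\sigma_1^{-1}$. Let $\varphi$ and $\psi$ be the images
under $\Theta$ of the restrictions of the $\varphi_N$ to $\Sigma$, and of the
$(\rho\ot\id)\psi_N$. The two inclusions in \eqref{eq:hyp} hold because $\varphi_N$ and
$\psi_N$ preserve weights. The equality in \eqref{eq:hyp} can be checked on the lowest
component, where it holds by the choice of $\rho$. Let $r$ and $\kappa$ be as in
\eqref{eq:kappa}.

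\begin{step}
\emph{We have $\kappa\ge0$. If $r=r(\mu)$ and $S^2=0$, then $\kappa>0$.}
\end{step}
We may assume that $r=r(\mu)$. Take $N=d$. Then $\gr^r\Mc_N(\mu)\neq0$, because
$\omega\ot\mu\subset J^r$. The map $\varphi_N$ induces a morphism of pure Hodge modules
\[\alpha\colon\gr^{r-1}j_!\mathcal G\to\gr^r\Mc_N(\mu).\]
By Theorem \ref{thm:DV}, the target is polarized by $\gr(j_*q)\,\sigma_r$. Away from
$X_{m-1}$, $\mathcal G$ is a submodule of $\gr^1\Mc_N(\mu)$. So it is polarized by
$q'\sigma_1$, by the same theorem. A third application shows that the source of $\alpha$
is polarized by $\gr(j_*(q'\sigma_1))\,\sigma_{r-1}$. By Step 1, the adjoint of $\alpha$
for these polarizations is
\[\alpha^\dagger=\sigma_{r-1}^{-1}\circ\gr\big((\rho\ot\id)\psi_N\big)\circ\sigma_r.\]
Since $\Theta$ is faithful, \eqref{eq:kappa} gives $\alpha\alpha^\dagger=\kappa\id$. On the
multiplicity spaces of the simple summands, $\dagger$ is the adjoint for positive definite
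Hermitian forms. Hence $\kappa\ge0$, with equality only if $\alpha=0$.

Suppose that $S^2=0$. Then $W_{-r}j_!G=S\ot J^{r-1}$. By \eqref{eq:socle} the image of
$\varphi$ contains $J^r$, so the image of $\varphi_N$ contains $J^r\Mc_N(\mu)$. Morphisms
of mixed Hodge modules are strict for $W$. Thus $\alpha$ is surjective, and $\kappa>0$.

\begin{step}
\emph{Conclusion.}
\end{step}
Suppose that $r(\lambda)<r(\mu)$. Proposition \ref{prop:relation} and \eqref{eq:val} give
$\kappa=0$, so $S^2\neq0$ by Step 3. Then $A^i(\mu,\lambda)\ne0$ for some $i\ge2$, and
there is a path of length $i$ from $\mu$ to $\lambda$. By induction $r(\lambda)=r(\mu)$, a
contradiction.

Hence $r=r(\lambda)$. Now Proposition \ref{prop:relation} and \eqref{eq:val} force
$r(\mu)=r$ and
\[(\dim\Sigma)\,\ell_\lambda+\kappa\,\ell_\mu=0.\]
As $\kappa\ge0$ and $\ell_\lambda\ne0$, we conclude that $\ell_\lambda/\ell_\mu<0$.
\end{proof}

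\subsubsection*{Proof of Theorem \ref{thm:parity}}
The case $V=0$ is trivial. Otherwise, the bar and cobar complexes of $B$ are defined in
$\Sc$, and the functor $\Sc\to\Cc$ is exact. Since $\Omega_n=\Lc_n(\uno)$, Theorem
\ref{thm:KS} and Lemma \ref{lem:paths}\,(a) give a path of length $i$ from $\uno$ to each
$\lambda\in\Sc$ occurring in $\Tor_i$ or in $\Cotor^i$. By Proposition \ref{prop:sign},
\[(-1)^i\,\ell_\lambda/\ell_{\uno}>0.\]
By Lemma \ref{lem:descent}, two such objects, in homological degrees of different parity,
have no common summand in $\Cc$. \qed

\section{Rigidity and liftings}\label{sec:hopf}

We return to the field $\ku$. From now on, Yetter-Drinfeld modules over $B$ are taken in
$\Cc$. Properties \ref{v1}, \ref{v2}, the first claim of Lemma \ref{lem:proj} and the
simplicity of $L(\lambda)$ hold there for the same reasons.

\subsection{Odd cohomology}

\begin{prop}\label{prop:odd}
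Let $B$ be a finite Nichols algebra in a braided fusion category. Then
$\Ext^n_{\Yc(B)}(\uno,\uno)=0$ for odd $n$.
\end{prop}
\begin{proof}
Every graded $Y\in\Yc(B)$ is a quotient of $Y\ot\oM(\uno)$ and embeds in
$Y\ot\oM{}^\vee(\uno)$. So $\uno$ has a graded resolution $P_\bullet$ by objects free over
$B$, and a graded coresolution $I^\bullet$ by cofree ones.

Filter $P_i$ by the submodules generated in degrees $\le a$. These are subcomodules, as the
coaction does not raise the degree. The quotients are the Verma modules on the homogeneous
components of $P_i/B^+P_i$. Dually, $I^j$ has a canonical filtration whose quotients are the
dual Verma modules on the components of $(I^j)^{\co B}$.

By Lemma \ref{lem:proj}, $\Ext^{>0}(\oM(\mu),\oM{}^\vee(\lambda))=0$. Hence
$\Hom(P_\bullet,I^\bullet)$ computes $\Ext^\bullet(\uno,\uno)$. By \ref{v1}, this complex
has a filtration, finite in each degree, with associated graded complex
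$\Hom_{\Cc}(P_\bullet/B^+P_\bullet,(I^\bullet)^{\co B})$. The $n$-th cohomology of the
latter is $\oplus_{i+j=n}\Hom_{\Cc}(\Tor_i,\Cotor^j)$. It vanishes for odd $n$ by Theorem
\ref{thm:parity}.
\end{proof}

\subsection{Deformations}\label{subsec:def}
Let $K$ be a Hopf algebra. Consider the normalized Gerstenhaber-Schack bicomplex
\[C^{p,q}\subset\Hom(K^{\ot p},K^{\ot q}),\qquad p,q\ge0.\]
Its total cohomology is $\Ext^\bullet_{D(K)}(\ku,\ku)$, see \cite{T}. The row $q=0$ is a
quotient complex that computes $\Ext_K^\bullet(\ku,\ku)$, and the projection induces the
restriction map. We use the following interpretation, see \cite{GS}.
\begin{itemize}[leftmargin=*,label=$\circ$]
\item The 3-cocycles without component in $C^{3,0}$ are the first order deformations of $K$
as a quasi-bialgebra. The coboundaries of $C^{1,1}\oplus C^{0,2}$ are the deformations given
by changes of basis and twists.
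\item Dually, the 3-cocycles without component in $C^{0,3}$ are the first order deformations
as a coquasi-bialgebra. The coboundaries of $C^{1,1}\oplus C^{2,0}$ are those given by changes
of basis and gauge transformations.
\end{itemize}

\begin{lemma}\label{lem:twist}
Assume that $K$ is quasitriangular and $\Ext^3_{D(K)}(\ku,\ku)=0$. Let $\mathcal Q$ be the
scheme of quasi-bialgebra structures on $K$ with the given unit and counit. Let $\mathcal T$ be
the smooth variety of pairs consisting of a normalized twist and a change of basis fixing the
unit and the counit. Then the map $\mathcal T\to\mathcal Q$ that applies a pair to $K$ is smooth
at the trivial pair.
\end{lemma}
\begin{proof}
We have an exact sequence
\[\Ext^2_{D(K)}(\ku,\ku)\to\Ext_K^2(\ku,\ku)\to H^3(C^{\bullet,\ge1})\to\Ext^3_{D(K)}(\ku,\ku).\]
The $R$-matrix gives a retraction $D(K)\to K$, so the first map is surjective. Hence
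$H^3(C^{\bullet,\ge1})=0$. That is, $\mathcal T\to\mathcal Q$ is surjective on Zariski tangent
spaces. A morphism with smooth source that has this property at a point is smooth there.
\end{proof}

\begin{lemma}\label{lem:cocycle}
Let $H$ have an ascending Hopf algebra filtration, indexed by the non-negative integers, and
let $K=\gr H$. If $\Ext^3_{D(K)}(\ku,\ku)=0$, then $H$ is a cocycle deformation of $K$.
\end{lemma}
\begin{proof}
Identify $H$ with $K$ as a filtered vector space, preserving the unit and the counit. Consider
a coquasi-bialgebra structure on this space that differs from that of $K$ by maps lowering the
degree by at least $e\ge1$. The structure of $H$ is one, with $e=1$.

The components of degree $-e$ of the associator, the multiplication and the comultiplication
form a 3-cocycle. It is the coboundary of a cochain of degree $-e$. As $C^{0,2}$ lies in
non-negative degrees, this cochain has the form $(g,\gamma)\in C^{1,1}\oplus C^{2,0}$. Apply the
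change of basis $\id\pm g$ and the gauge transformation $\epsilon\ot\epsilon\pm\gamma$, with the
signs that cancel the cocycle. Both are invertible, because $g$ and $\gamma$ have negative
degree. This replaces $e$ by $e+1$.

After finitely many steps we reach $K$. A gauge transformation between two trivial associators
is a 2-cocycle.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:main}}
(a) The category $\yd H$ is the $\Gamma$-equivariantization of a $\Gamma$-graded category with
neutral component $\Yc(B)$, cf.\ \cite[\S4]{DGNO}. Hence
\[\Ext^n_{D(H)}(\ku,\ku)=\Ext^n_{\Yc(B)}(\uno,\uno)^\Gamma,\]
and Proposition \ref{prop:odd} applies.

(c) This follows from (a) and Lemma \ref{lem:twist}, since smooth maps are open.

(b) Let $D=D(H)$ and $\mathcal Z=\rep D$. As $D$ is factorizable, the center of $\mathcal Z$ is
$\mathcal Z\boxtimes\mathcal Z^{\mathrm{rev}}$, where the first factor is embedded by the
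canonical $R$-matrix $\mathcal R$, see \cite{Sc}. By (a) and the K\"unneth formula,
$\Ext^3_{D(D)}(\ku,\ku)=0$. So Lemma \ref{lem:twist} applies to $D$.

The double depends algebraically on the Hopf algebra structure, and a smooth map has \'etale
local sections. Thus $H$ has a connected \'etale neighborhood $\mathcal U$ in the variety of Hopf
algebra structures with the following property. There is an algebraic family of $R$-matrices
$(\mathcal R_u)_{u\in\mathcal U}$ on $D$, passing through $\mathcal R$, such that $\rep D(H_u)$ is
braided equivalent to $(\mathcal Z,\mathcal R_u)$. We claim that $\mathcal R_u=\mathcal R$.

Let $\iota_u$ be the embedding of $\mathcal Z$ into its center given by $\mathcal R_u$. If $X$ is
simple, then $(\iota_u(X))_u$ is a connected family of simple modules over a finite-dimensional
algebra. So $\iota_u(X)\simeq X\boxtimes\uno$. The subcategory $\mathcal Z\boxtimes\uno$ is closed
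under extensions, because $\Ext^1_D(\ku,\ku)=0$. Therefore $\iota_u$ takes all its values in
$\mathcal Z\boxtimes\uno$, which means that $\mathcal R_u=\mathcal R$.

So the Morita class of $H$ contains the image of $\mathcal U$, a Zariski neighborhood of $H$. The
same argument applies to every other member of the class. \qed

\subsection{The diagram}
A Hopf algebra in $\Cc$ is \emph{connected} if the wedge powers of $\uno$ exhaust it. The next
argument is the usual way to exploit the case $(2,1)$ of Theorem \ref{thm:parity},
cf.\ \cite{AKM,Me}.

\begin{lemma}\label{lem:connected}
Let $T$ be a connected Hopf algebra in a braided fusion category $\Cc$. Then the identity of
$\Pc(T)$ extends to an isomorphism $\toba(\Pc(T))\simeq T$.
\end{lemma}
\begin{proof}
Let $P=\Pc(T)$. Filter the subalgebra generated by $P$ by word length. The associated graded
algebra projects onto $\toba(P)$, so $\toba(P)$ is finite.

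Suppose that the relations of $\toba(P)$ of degree $<n$ hold in $T$. Then the relations of degree
$n$ take primitive values in $T$. They define a morphism from the part of degree $n$ of $\Tor_2$
to $P=\Tor_1$, which is 0 by Theorem \ref{thm:parity}. By induction we obtain a morphism of Hopf
algebras $\toba(P)\to T$. It is injective, because it is injective on primitives.

In particular, a graded Hopf algebra in $\Cc$ generated in degree one is a Nichols algebra. Apply
this to the dual of $\gr T$, taken for the coradical filtration. We get $\gr T\simeq\toba(P)$. So
$T$ and $\toba(P)$ have the same length, and the lemma follows.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:liftings}}
Identify $\yd L$ with $\Yc(B)$, where $B=\toba(V)$ in $\Cc$. Let $R=\toba(Z)$ in case (a), and let
$R$ be the diagram of $H$ in case (b). In both cases $R$ is a connected graded Hopf algebra in
$\Yc(B)$ with $\Pc(R)=R^1=:Z$. For the diagram this is proved in \cite[\S3.4]{AA}.

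The bosonization $T=R\# B$ is a Hopf algebra in $\Cc$, graded by the degree in $R$. It is
connected, because its component $B$ of degree 0 is. Its primitives of degree 0 form $V$. Its
primitives of positive degree are the primitives of $R$ with trivial coaction of $B$. So
$\Pc(T)=V\oplus U$ with $U=Z^{\co B}$, and Lemma \ref{lem:connected} gives
\[R\# B\simeq\toba(V\oplus U).\]
Hence $R$ is generated by the submodule $B\cdot U\subset Z$. It follows that $Z=B\cdot U$ and that
$R\simeq\toba(Z)$.

Now grade $\toba(V\oplus U)$ by $\deg V=1$, $\deg U=0$. Then $Z$ becomes a graded Yetter-Drinfeld
module with $Z^0=U$. By \ref{v1} we get morphisms
\[\oM(U)\to Z\to\oM{}^\vee(U)\]
whose composite is $\overline s_U$. The first is surjective, as $Z=B\cdot U$. The second is
injective, as it is injective on $Z^{\co B}=U$. Thus $Z\simeq L(U)$ is semisimple. This proves (a).

For (b), let $K=\gr H\simeq R\# L$. By the transitivity of Yetter-Drinfeld modules \cite{Be}, there
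are braided equivalences
\[\yd K\simeq\Yc(R)\simeq\Yc(R\# B)\simeq\Yc(\toba(V\oplus U)).\]
So $K$ is of Nichols type. By Proposition \ref{prop:odd} and Lemma \ref{lem:cocycle}, $H$ is a
cocycle deformation of $K\simeq\toba(Z)\# L$. In particular, $H$ is of Nichols type. \qed

\begin{thebibliography}{DGNO}
\bibitem[AA]{AA} Andruskiewitsch, N., Angiono, I.: \emph{On Nichols algebras over basic Hopf
algebras}. \texttt{arXiv:1802.00316}.
\bibitem[AC]{AC} Andruskiewitsch, N., Cuadra, J.: \emph{On the structure of (co-Frobenius) Hopf
algebras}. J. Noncommut. Geom. \textbf{7} (2013).
\bibitem[AG]{AG} Andruskiewitsch, N., Garc\'\i a, G. A.: \emph{Quantum subgroups of a simple
quantum group at roots of one}. Compos. Math. \textbf{145} (2009).
\bibitem[AHV]{AHV} Andruskiewitsch, N., Heckenberger, I., Vendramin, L.: \emph{Pointed Hopf
algebras of odd dimension and Nichols algebras over solvable groups}. \texttt{arXiv:2411.02304}.
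\bibitem[AS1]{AS1} Andruskiewitsch, N., Schneider, H.-J.: \emph{Lifting of quantum linear spaces
and pointed Hopf algebras of order $p^3$}. J. Algebra \textbf{209} (1998).
\bibitem[AS2]{AS2} Andruskiewitsch, N., Schneider, H.-J.: \emph{Finite quantum groups and Cartan
matrices}. Adv. Math. \textbf{154} (2000).
\bibitem[An]{An} Angiono, I.: \emph{On Nichols algebras of diagonal type}. J. Reine Angew. Math.
\textbf{683} (2013).
\bibitem[AAM]{AAM} Angiono, I., Ardizzoni, A., Menini, C.: \emph{Cohomology and
coquasi-bialgebras in the category of Yetter-Drinfeld modules}. \texttt{arXiv:1509.04844}.
\bibitem[AnG]{AnG} Angiono, I., Garc\'\i a Iglesias, A.: \emph{Liftings of Nichols algebras of
diagonal type II. All liftings are cocycle deformations}. Selecta Math. \textbf{25} (2019).
\bibitem[AKM]{AKM} Angiono, I., Kochetov, M., Mastnak, M.: \emph{On rigidity of Nichols
algebras}. J. Pure Appl. Algebra \textbf{219} (2015).
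\bibitem[BB]{BB} Beilinson, A., Bernstein, J.: \emph{A proof of Jantzen conjectures}. Adv. Soviet
Math. \textbf{16} (1993).
\bibitem[BGS]{BGS} Beilinson, A., Ginzburg, V., Soergel, W.: \emph{Koszul duality patterns in
representation theory}. J. Amer. Math. Soc. \textbf{9} (1996).
\bibitem[BNPP]{BNPP} Bendel, C., Nakano, D., Parshall, B., Pillen, C.: \emph{Cohomology for
quantum groups via the geometry of the nullcone}. Mem. Amer. Math. Soc. \textbf{229} (2014).
\bibitem[Be]{Be} Bespalov, Y.: \emph{Crossed modules and quantum groups in braided categories}.
Appl. Categ. Structures \textbf{5} (1997).
\bibitem[BD]{BD} Bespalov, Y., Drabant, B.: \emph{Hopf (bi-)modules and crossed modules in
braided monoidal categories}. J. Pure Appl. Algebra \textbf{123} (1998).
\bibitem[BKLT]{BKLT} Bespalov, Y., Kerler, T., Lyubashenko, V., Turaev, V.: \emph{Integrals for
braided Hopf algebras}. J. Pure Appl. Algebra \textbf{148} (2000).
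\bibitem[BFS]{BFS} Bezrukavnikov, R., Finkelberg, M., Schechtman, V.: \emph{Factorizable sheaves
and quantum groups}. Lecture Notes in Math. \textbf{1691} (1998).
\bibitem[DV]{DV} Davis, D., Vilonen, K.: \emph{Mixed Hodge modules and real groups}.
\texttt{arXiv:2202.08797}.
\bibitem[De]{De} Deligne, P.: \emph{Un th\'eor\`eme de finitude pour la monodromie}. Progr. Math.
\textbf{67} (1987).
\bibitem[DGNO]{DGNO} Drinfeld, V., Gelaki, S., Nikshych, D., Ostrik, V.: \emph{On braided fusion
categories I}. Selecta Math. \textbf{16} (2010).
\bibitem[E]{E} Etingof, P.: \emph{On Vafa's theorem for tensor categories}. Math. Res. Lett.
\textbf{9} (2002).
\bibitem[EG]{EG} Etingof, P., Gelaki, S.: \emph{On families of triangular Hopf algebras}. Int.
Math. Res. Not. (2002).
\bibitem[ENO]{ENO} Etingof, P., Nikshych, D., Ostrik, V.: \emph{On fusion categories}. Ann. of
Math. \textbf{162} (2005).
\bibitem[GG]{GG} Garc\'\i a, G. A., Giraldi, J. M. J.: \emph{On Hopf algebras over quantum
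subgroups}. J. Pure Appl. Algebra \textbf{223} (2019).
\bibitem[GNN]{GNN} Gelaki, S., Naidu, D., Nikshych, D.: \emph{Centers of graded fusion
categories}. Algebra Number Theory \textbf{3} (2009).
\bibitem[GS]{GS} Gerstenhaber, M., Schack, S. D.: \emph{Algebras, bialgebras, quantum groups, and
algebraic deformations}. Contemp. Math. \textbf{134} (1992).
\bibitem[GK]{GK} Ginzburg, V., Kumar, S.: \emph{Cohomology of quantum groups at roots of unity}.
Duke Math. J. \textbf{69} (1993).
\bibitem[GKP]{GKP} Geer, N., Kujawa, J., Patureau-Mirand, B.: \emph{M-traces in (non-unimodular)
pivotal categories}. Algebr. Represent. Theory \textbf{25} (2022).
\bibitem[G1]{G1} Godfard, P.: \emph{Hodge structures on conformal blocks}.
\texttt{arXiv:2406.07459}.
\bibitem[G2]{G2} Godfard, P.: \emph{Semisimplicity of conformal blocks}.
\texttt{arXiv:2507.06318}.
\bibitem[KS]{KS} Kapranov, M., Schechtman, V.: \emph{Shuffle algebras and perverse sheaves}. Pure
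Appl. Math. Q. \textbf{16} (2020).
\bibitem[Ma]{Ma} Masuoka, A.: \emph{Defending the negated Kaplansky conjecture}. Proc. Amer.
Math. Soc. \textbf{129} (2001).
\bibitem[Me]{Me} Meir, E.: \emph{Geometric perspective on Nichols algebras}. J. Algebra
\textbf{601} (2022).
\bibitem[Sa]{Sa} Saito, M.: \emph{Mixed Hodge modules}. Publ. Res. Inst. Math. Sci. \textbf{26}
(1990).
\bibitem[Sc]{Sc} Schneider, H.-J.: \emph{Some properties of factorizable Hopf algebras}. Proc.
Amer. Math. Soc. \textbf{129} (2001).
\bibitem[St]{St} \c Stefan, D.: \emph{The set of types of $n$-dimensional semisimple and
cosemisimple Hopf algebras is finite}. J. Algebra \textbf{193} (1997).
\bibitem[T]{T} Taillefer, R.: \emph{Cohomology theories of Hopf bimodules and cup-product}.
Algebr. Represent. Theory \textbf{7} (2004).
\bibitem[XH]{XH} Xiong, R., Hu, N.: \emph{Classification of finite-dimensional Hopf algebras over
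dual Radford algebras}. \texttt{arXiv:2209.12518}.
\end{thebibliography}
\end{document}
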